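\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calP}{\mathcal P}
\newcommand{\calX}{\mathcal X}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\abs}{\mathrm{abs}}

\begin{document}

\title[Veech surfaces in algebraic families]{Tautological heights and finiteness of Veech surfaces in algebraic families}
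\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H10, 14H15, 14G40, 32G15}
\keywords{Veech surfaces, Teichm\"uller curves, complete families of curves, heights, unlikely intersections}


\begin{abstract}
Veech surfaces are dense in every stratum of abelian differentials. We prove that a complete curve in $\MM_g$ defined over $\Qbar$ nevertheless meets only finitely many of the Teichm\"uller curves they generate, unless its members cover a fixed elliptic curve or it lifts to a complete curve in a stratum. We also prove that an algebraic curve of differentials over $\Qbar$ along which two zeros collide contains only finitely many Veech surfaces, unless it consists of torus covers. Neither result needs a singular fiber or a hypothesis on monodromy. The key step shows that the heights of square-tiled surfaces satisfy, up to a logarithmic error, the relations between tautological classes that hold on Teichm\"uller curves. A pencil in the gothic locus shows that the first result fails for quadratic differentials and that the second fails without a collision.
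\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\bbP\Omega\MM_g$ be the projectivization of the Hodge bundle $\bbE$ over $\MM_g$, where $g\geq 2$. It is stratified by the orders $\mu=(m_1,\ldots,m_n)$ of the zeros. A point $(X,[\omega])$ is a \emph{Veech surface} if its $\SL_2(\bbR)$-orbit is closed. The image of that orbit in $\MM_g$ is a \emph{Teichm\"uller curve}. Unless stated otherwise, Teichm\"uller curves are generated by abelian differentials. We call $(X,[\omega])$ a \emph{torus cover} if $\omega$ is pulled back by a map from $X$ to an elliptic curve, and \emph{square-tiled} if the map can be chosen to send all zeros of $\omega$ to the origin. Square-tiled surfaces are exactly the Veech surfaces with trace field $\bbQ$ \cite{GJ}, and they are dense in every stratum.

Eskin--Filip--Wright \cite{EFW} determined which $\SL_2(\bbR)$-invariant varieties contain a dense set of Teichm\"uller curves. A notable one is the gothic locus of McMullen--Mukamel--Wright \cite{MMW}, whose dynamical invariants were studied by Chen \cite{C} through test curves and relations between tautological classes. We ask how Teichm\"uller curves can meet an algebraic family that is \emph{not} invariant. Our tool is an arithmetic form of such relations.

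Let $\eta$ be the first Chern class of the tautological bundle $\OO(-1)$, let $\lambda_1=c_1(\bbE)$, and let $\kappa=12\lambda_1$. For $B\subset\MM_g$ denote by $\bbP\Omega B$ its preimage in $\bbP\Omega\MM_g$. Our first result concerns complete families.

\begin{theorem}
\label{thm:complete}
Let $B\subset\MM_g$ be an irreducible complete subvariety defined over $\Qbar$. Suppose that $\dim B\leq 1$, or that $4\lambda_1-(g-1)\eta$ is ample on $\bbP\Omega B$. Then $B$ meets only finitely many Teichm\"uller curves, unless one of the following holds:
\begin{enumerate}[{\rm (i)}]
\item $\bbP\Omega B$ contains a complete curve lying in a single stratum;
\item $B$ contains a complete curve all of whose members cover a fixed elliptic curve.
\end{enumerate}
\end{theorem}

No example of (i) is known (see \cite[Section 6]{CY}), and Mullane \cite{Mu} showed that there is none for $g\leq 5$. By \eqref{eq:relations} below, a curve as in (i) satisfies $(g-1)\deg\eta\geq 4\deg\lambda_1\geq 0$. In case (ii), $\bbE$ has a summand of degree zero on the curve. Hence neither exception occurs if $B$ is a point, or a curve on which $\bbE$ is semistable. For $g\leq 4$ the ampleness hypothesis holds for every $B$, because $\Lambda^{g-1}\bbE$ is nef and $\lambda_1$ is ample on $B$.

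Our second result does not require completeness.

\begin{theorem}
\label{thm:collision}
Let $Z\subset\bbP\Omega\MM_g$ be an irreducible algebraic curve defined over $\Qbar$ which is not contained in a single stratum. Then $Z$ contains only finitely many Veech surfaces, unless every member of $Z$ is a torus cover.
\end{theorem}

The exception is necessary, as one sees by moving a branch point of a torus cover.

To describe the method, let $\psi_i$ be the cotangent line class at the $i$-th zero and set
$$\kappa_\mu=2g-2+\sum_{i=1}^n\frac{m_i}{m_i+1}.$$
Zeros never collide along a Teichm\"uller curve, and this yields the relations $(m_i+1)\psi_i=\eta$ and $\kappa=\kappa_\mu\eta$ (see \cite{CM}). We show that the zeros of a square-tiled surface over a number field can hardly collide at any place of that field. Consequently the same relations hold for heights. In the next statement $h\geq 1$ is an ample Weil height and $d(y)$ is the degree of $y$. The precise conventions are in Section~\ref{sec:heights}.

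\begin{theorem}
\label{thm:height}
Let $Y$ be a projective variety over a number field carrying a family of abelian differentials on smooth curves, with labeled zeros and general signature $\mu$. Then the square-tiled points $y\in Y(\Qbar)$ of signature $\mu$ satisfy
\begin{eqnarray*}
(m_i+1)\,h_{\psi_i}(y) & = & h_\eta(y)+O\big(\log (2d(y)h(y))\big),\\
h_\kappa(y) & = & \kappa_\mu\, h_\eta(y)+O\big(\log (2d(y)h(y))\big).
\end{eqnarray*}
The implied constants do not depend on the number of squares.
\end{theorem}

We remark that the gothic locus marks the limits of these results. Section~\ref{sec:gothic} describes a point of the flex locus that lies on infinitely many Teichm\"uller curves generated by quadratic differentials. The same example shows that Theorem~\ref{thm:collision} is false for curves inside a single stratum. We do not classify such curves, and we do not know whether exception (i) can be removed.

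Theorems~\ref{thm:complete} and~\ref{thm:collision} belong to the theory of unlikely intersections. For strata this viewpoint was developed by Bainbridge--Habegger--M\"oller \cite{BHM}, Klingler--Lerer \cite{KL}, and Baldi--Urbanik \cite{BU}. The finiteness theorems of \cite{BHM, EFW, BU} count invariant varieties, rather than their isolated intersections with another variety. The closest results for isolated intersections are those of Daw--Orr \cite{DO} on curves in the moduli space of abelian varieties. They require a totally degenerate fiber, so they do not apply to complete families. We follow the counting strategy of Pila--Zannier \cite{PZ} and Masser--Zannier \cite{MZ}, and the new input is the height bound. The use of torsion conditions on the zeros of Veech surfaces goes back to M\"oller \cite{Mo}, and our study of $p$-adic primitives on residue discs is modeled on Coleman \cite{Co}.

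\section{Heights of square-tiled surfaces}
\label{sec:heights}

By a \emph{family} over an irreducible variety $Y$ we mean a smooth proper family of genus $g$ curves $f\colon\calX\to Y$, a line subbundle $L$ of its Hodge bundle, and distinct sections $z_1,\ldots,z_n$ such that the zero divisor of $f^*L\to K_f$ is $\sum m_iz_i$. Here $K_f$ is the relative canonical bundle. The sections are allowed to meet. We write $\omega=\omega_y$ for a generator of $L_y$, and $J_y$ for the Jacobian of the fiber $X_y$. Every irreducible subvariety of $\bbP\Omega\MM_g$ has a finite normal cover that carries a family.

Let $\Delta_{ij}$ be the effective Cartier divisor on $Y$ where $z_i=z_j$. Restricting $K_f\cong f^*L\otimes\OO(\sum m_iz_i)$ to $z_i$, and pairing it with $K_f$, we obtain the linear equivalences
\begin{eqnarray}
\label{eq:relations}
(m_i+1)\psi_i=\eta+\sum_{j\neq i}m_j\Delta_{ij},\qquad \kappa=(2g-2)\eta+\sum_i m_i\psi_i .
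\end{eqnarray}

In this section the family is defined over a number field $k\subset\bbC$, and $Y$ is either normal and projective or a smooth curve. Let $\overline Y$ be $Y$ in the first case and its smooth completion in the second. Fix an ample logarithmic Weil height $h\geq 1$ on $\overline Y$, and set
$$d(y)=[k(y):k],\qquad c(y)=2d(y)h(y).$$
A \emph{square-tiled point} is a point $y\in Y(\Qbar)$ at which the $z_i$ are distinct and $(X_y,[\omega])$ is square-tiled. This property is preserved by Galois conjugation. The letter $C$ and all implied constants are independent of $y$. We call a quantity \emph{polynomially bounded} if it is $\ll c(y)^C$. Enlarging $k$ or passing to a finite cover changes $d$ and $h$ by bounded factors, and we do so freely.

\subsection*{Endomorphisms that identify the zeros}
Let $|u|$ be the Rosati norm of $u\in\End(J_y)$. At every complex place it bounds the operator norm of $u$ on $\Lie J_y$ for the Hodge metric. Consider the left ideal
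$$I_y=\big\{u\in\End(J_y) : u(z_i-z_j)=0 \text{ for all } i,j\big\}.$$
If $y$ is square-tiled via $\pi\colon X_y\to E$, then $u_0=\pi^*\pi_*$ satisfies
\begin{eqnarray}
\label{eq:u0}
u_0\in I_y,\qquad u_0^*\omega=(\deg\pi)\,\omega,\qquad u_0^*H^0(X_y,K)=\bbC\omega .
\end{eqnarray}
We have no a priori bound for $\deg\pi$. The following lemma is the substitute.

\begin{lemma}
\label{lem:basis}
For $y\in Y(\Qbar)$, the lattice $I_y$ has a basis $v_1,\ldots,v_r$ with polynomially bounded norms.
\end{lemma}

\begin{proof}
We use the following known estimates. Let $A$ be a principally polarized abelian variety of fixed dimension over a number field $K$, with stable Faltings height $h_F(A)$. Then each of the following is bounded by a fixed power of $2[K:\bbQ]\max(1,h_F(A))$:
\begin{enumerate}[(a)]
\item the discriminant of $\End_K(A)$ \cite{MW, GR1};
\item the order $\tau$ of the torsion subgroup of $A(K)$ \cite{GR2};
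\item the inverse of the least nonzero N\'eron--Tate height $b$ on $A(K)$ \cite{BG}.
\end{enumerate}
Moreover, if $P_1,\ldots,P_s\in A(K)$ have N\'eron--Tate heights at most $q$, where $q\geq b$, then their lattice of relations has a basis with entries at most $s^{s-1}\tau(q/b)^{(s-1)/2}$ \cite[Theorem A]{Ma}.

All endomorphisms of $J_y$ are defined over an extension $K$ of $k(y)$ of bounded degree. Both $h_F(J_y)$ and the N\'eron--Tate height of $\nu=(z_i-z_1)_{i\geq 2}\in J_y^{n-1}$ are $\ll h(y)$. A nonzero endomorphism has norm at least one, so by (a) and Minkowski's theorem $\End(J_y)$ has a basis $u_1,\ldots,u_s$ with polynomially bounded norms. Here $s\leq 4g^2$. The points $u_l\nu$ have polynomially bounded heights, and $I_y$ is their lattice of relations. The lemma follows from (b), (c) and \cite{Ma}.
\end{proof}

\subsection*{Distance between the zeros}
We begin with an estimate at finite places.

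\begin{lemma}
\label{lem:padic}
Let $F$ be a nonconstant analytic function on the open unit disc over $\bbC_p$. Suppose that $F'$ has at most $2g-2$ zeros, counted with multiplicity, and that $F$ vanishes at all of them. Then any two distinct zeros $x_1,x_2$ of $F'$ satisfy
$$\log\frac{1}{|x_1-x_2|}\leq 4g^2\,\frac{\log p}{p}.$$
\end{lemma}

\begin{proof}
We may assume $x_1=0$, and we write $F=\sum_{l\geq 1}a_lx^l/l$. Let $\rho_1<\cdots<\rho_s$ be the nonzero absolute values of the zeros of $F'$, and set $\rho_{s+1}=1$. Fix $i\leq s$, and let $m$ be the number of zeros of $F'$ in $|x|\leq\rho_i$, counted with multiplicity. Since $F'$ has no zero with $\rho_i<|x|<\rho_{i+1}$, its Newton polygon gives
$$|a_l|\,\rho_{i+1}^{\,l}\leq|a_{m+1}|\,\rho_{i+1}^{\,m+1}\quad\text{for all } l.$$
At least two of these $m$ zeros are distinct, so $F$ has at least $m+2$ zeros in $|x|\leq\rho_i$. Hence for some $l\geq m+2$ we have
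$$|a_l/l|\,\rho_i^{\,l}\geq|a_{m+1}/(m+1)|\,\rho_i^{\,m+1}\geq|a_{m+1}|\,\rho_i^{\,m+1}.$$
Together these give $(\rho_i/\rho_{i+1})^{l-m-1}\geq|l|$. Now $l-m-1\geq l/(m+2)\geq l/(2g)$ and $\ord_p(l)\leq l/p$. Therefore $\log(\rho_{i+1}/\rho_i)\leq 2g(\log p)/p$. Summing over $i\leq s\leq 2g$ proves the lemma.
\end{proof}

\begin{proposition}
\label{prop:integral}
Let $\Delta$ be an effective Cartier divisor on $\overline Y$ whose support lies in $\bigcup\Delta_{ij}\subset Y$. Then every square-tiled point satisfies $|h_\Delta(y)|\ll\log c(y)$.
\end{proposition}

\begin{proof}
Since $y\notin\Delta$, only the upper bound needs proof. Write $h_\Delta(y)$ as the weighted sum of the local heights $\ell_w(y)$ over the places $w$ of $k(y)$.

The support of $\Delta$ is proper and $f$ is smooth over it. Hence for each place $v$ of $k$ there is a $v$-adic neighborhood of $\Delta$ in $Y$ with the following properties, for $w$ above $v$. Outside the neighborhood, $\ell_w(y)=O_v(1)$. Inside it, each $z_i(y)$ is the center of an open coordinate disc in $X_y$ of uniform radius, which we normalize to be one, and
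\begin{eqnarray}
\label{eq:local}
\ell_w(y)\leq C\log\frac{1}{\delta_w(y)}+O_v(1).
\end{eqnarray}
Here $\delta_w(y)$ is the least distance from the center of one of these discs to another zero in it, and $\delta_w(y)=1$ if there is no such zero. Inequality \eqref{eq:local} holds because a multiple of $\sum\Delta_{ij}$ dominates $\Delta$.

For all but finitely many $v$ we can use an integral model. The neighborhood then consists of the points that reduce to $\Delta$, the discs are residue discs of a smooth model of $X_y$, and both terms $O_v(1)$ vanish. We call these places good.

Suppose first that $w$ lies over a prime $p$. Let $D$ be one of the discs, and let $\pi\colon X_y\to E$ be the square tiling. We claim that $\pi(D)$ lies in the residue disc of the origin. If $E$ has potentially good reduction, this holds because a disc has no Berkovich point of positive genus, so $\pi(D)$ misses the point of genus one. Otherwise $\pi|_D$ lifts to the Tate uniformization, and a unit on $D$ that takes the value $1$ is everywhere at distance less than one from $1$.

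The invariant differential of $E$ has a primitive on that residue disc which vanishes at the origin. Its pullback is a primitive of $\omega$ on $D$ which vanishes at all zeros of $\omega$ in $D$. By Lemma~\ref{lem:padic},
$$\ell_w(y)\leq C\,\frac{\log p}{p}+O_v(1).$$
At a good place, $\ell_w(y)$ is either zero or at least $(\log p)/[k(y):\bbQ]$. Hence it vanishes unless $p\ll d(y)$. The finite places therefore contribute at most
$$O(1)+C\sum_{p\ll d(y)}\frac{\log p}{p}\ll\log(2d(y)).$$

Now suppose that $w$ is archimedean. Choose $C_0$ such that $|v_l|\ll c(y)^{C_0}$ in Lemma~\ref{lem:basis}. It suffices to prove that $\delta_w(y)\gg c(y)^{-C_0}$ in a compact neighborhood of $\Delta$. If this fails, then for some complex embedding of $k$ there is a convergent sequence of square-tiled points with $\delta_w(y)\,c(y)^{C_0}\to 0$. We may assume that the closest pair of zeros is always $z_1,z_2$.

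Let $x$ be a fiber coordinate near their common limit, and rescale it to
$$\xi=\frac{x-x(z_1)}{x(z_2)-x(z_1)}.$$
Pass to a subsequence along which $\xi(z_i)$ converges in $\bbC\cup\{\infty\}$ for every zero with the same limit as $z_1$. Let $S$ be the set of those $i$ for which the limit $\xi_i$ is finite. Locally $\omega$ is a unit times $\prod(x-x(z_i))^{m_i}dx$. Hence suitable multiples of $\omega$ converge locally uniformly to $P'(\xi)\,d\xi$, where
$$P'(\xi)=\prod_{i\in S}(\xi-\xi_i)^{m_i},\qquad P(0)=0.$$

For $i\in S$, integration along the short path from $z_1$ to $z_i$ defines a logarithm $\gamma_i\in\Lie J_y$ of $z_i-z_1$, of norm $O(\delta_w(y))$. Since $v_l\in I_y$, the vector $v_l\gamma_i$ is a period of $J_y$. Its norm tends to zero while $J_y$ stays in a compact family. Thus eventually $v_l\gamma_i=0$ for all $l$. It follows that $u_0\gamma_i=0$, and then \eqref{eq:u0} gives $\omega(\gamma_i)=0$.

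In the limit, $P(\xi_i)=0$ for all $i\in S$. Since $\xi_1=0$ and $\xi_2=1$, the polynomial $P$ has at least $2+\sum_{i\in S}m_i$ roots. This exceeds its degree, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
Apply Proposition~\ref{prop:integral} to each $\Delta_{ij}$ and take heights in \eqref{eq:relations}.
\end{proof}

Once the height of $y$ is small, we can also control the tiling.

\begin{lemma}
\label{lem:tiling}
Consider a set of square-tiled points on which $h(y)\ll\log c(y)$. Then $h(y)\ll\log(2d(y))$, and there exists $u\in I_y$ with $u^*H^0(X_y,K)=\bbC\omega$ and $|u|\ll d(y)^C$.
\end{lemma}

\begin{proof}
The first claim is immediate from the definition of $c(y)$.

After a finite cover, $\overline Y$ has a projective integral model over which $\calX$ extends to a stable family. Its Hodge bundle specializes at $y$ to the lattice of N\'eron differentials, which every endomorphism preserves. At archimedean places the Hodge metric has at most logarithmic singularities on $\overline Y$. Fix algebraic frames $\alpha_1,\ldots,\alpha_g$ of $\bbE$ on a finite open cover of $Y$. It follows that the matrix of $v_l^*$ in such a frame has height $\ll h(y)+\log|v_l|\ll\log(2d(y))$.

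The conditions $\omega\wedge u^*\alpha_a=0$ in $\Lambda^2H^0(X_y,K)$, imposed on $u=\sum b_lv_l$, are thus linear equations in $(b_l)$ of height $\ll\log(2d(y))$. They have a nonzero rational solution by \eqref{eq:u0}. The rational solutions span the common kernel of all Galois conjugates of these equations. At most $r$ of the conjugate equations suffice to define this kernel, so it is a rational subspace of height $\ll\log(2d(y))$. Hence it contains a nonzero integer vector of size $\ll d(y)^C$.
\end{proof}

\section{Periods and finiteness}
\label{sec:finiteness}

For a family over $Y$, consider the local system $\bbH$ with fibers
$$\bbH_y=\Big\{(a,\gamma)\in\bbZ^{n-1}\times\Lie J_y : \exp\gamma=\sum_{i\geq 2}a_i(z_i-z_1)\Big\}.$$
It underlies an admissible variation of mixed Hodge structure on all of $Y$. It contains $H_1(X_y,\bbZ)$, and it equals $H_1(X_y,\{z_1,\ldots,z_n\};\bbZ)$ where the zeros are distinct. Let $V$ be the complex dual of a reference fiber. The functional $(a,\gamma)\mapsto\omega(\gamma)$ defines a multivalued period map $y\mapsto[\omega_y]\in\bbP V$.

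Denote by $O\subset\bbP V$ the Zariski closure of the image of a local branch of this map, and by $O_{\abs}$ the corresponding variety for absolute periods. Let $G$ be the identity component of the Zariski closure of the monodromy of $\bbH$, and let $G_u$ be its unipotent radical. In defining these objects we replace $Y$ by a smooth variety that is proper and generically finite over it. We may thus assume that the algebraic monodromy group is connected and that all endomorphisms of the geometric generic fiber of the relative Jacobian $J$ are defined over $Y$. The variety $O$ is irreducible and $G$-invariant. By Deligne's semisimplicity theorem, $G_u$ acts trivially on absolute periods.

\subsection*{Monodromy produced by collisions}
A \emph{chain of collisions of length $e$} is a sequence of nonempty irreducible closed subvarieties $Y=Y_0\supset Y_1\supset\cdots\supset Y_e$ such that, for each $l\geq 1$, two of the sections $z_i$ agree on $Y_l$ but not on $Y_{l-1}$. Such a chain lifts to every proper surjective cover of $Y$.

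\begin{lemma}
\label{lem:chain}
If $Y$ has a chain of collisions of length $e$, then $\dim O\geq e+\dim O_{\abs}$.
\end{lemma}

\begin{proof}
It suffices to show that the $G_u$-orbit of $[\omega_y]$ has dimension at least $e$ for general $y$. Let $A$ be the quotient of $J$ by the largest abelian subscheme on which $\omega$ vanishes identically. Then $\omega$ descends to $A$, and it does not vanish identically on any nonzero abelian subscheme of $A$.

We first construct sections $\nu_l$ of $A$ such that
\begin{eqnarray}
\label{eq:nu}
\nu_l|_{Y_l}=0\quad\text{and}\quad\nu_l|_{Y_{l-1}}\text{ is not torsion}.
\end{eqnarray}
At a general point of $Y_l$, the differential has a zero, say of order $m$, that splits into at least two distinct zeros at general nearby points of $Y_{l-1}$. A local primitive of $\omega$ vanishing at one of them has only $m+1$ zeros nearby, so it cannot vanish at all of them. Hence for some colliding pair $z_i,z_j$ the integral of $\omega$ along the short path between them is not identically zero on this germ of $Y_{l-1}$. Let $\nu_l$ be the image of $z_i-z_j$ in $A$. It vanishes on $Y_l$. If it were torsion on $Y_{l-1}$, it would vanish there. So would its small logarithm and hence the short integral. This proves \eqref{eq:nu}.

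Let $\nu=(\nu_1,\ldots,\nu_e)$, a section of $A^e$. The group $G_u$ acts on the logarithms of $\nu$ by translations, and these translations form a rational subspace of $H_1(A^e)$. By Andr\'e's normality theorem \cite[Theorem 1]{An} this subspace is a monodromy invariant Hodge substructure. It therefore equals $H_1(N)$ for an abelian subscheme $N\subset A^e$. Modulo $N$ the monodromy of $\log\nu$ is semisimple, so a multiple of $\nu$ has an invariant logarithm in $A^e/N$. By the theorem of the fixed part \cite{SZ}, a positive multiple of $\nu$ is the sum of a section of $N$ and a constant section of the constant part of $A^e$.

Let $N_l\subset A^l$ be the projection of $N$ to the first $l$ factors. Suppose that $N_l\to N_{l-1}$ has finite kernel. Then a positive multiple of $\nu_l$ equals $\sum_{a<l}\phi_a\nu_a$ plus a constant section, for some $\phi_a\in\End(A)$. This multiple is constant on $Y_{l-1}$ and zero on $Y_l$, so it is zero on $Y_{l-1}$. That contradicts \eqref{eq:nu}.

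Hence each of these kernels contains a nonzero abelian subscheme of $A$, on which $\omega$ is generically nonzero. By induction on $l$, the map $\omega^{\oplus e}\colon\Lie N_y\to\bbC^e$ is surjective for general $y$. Thus $G_u$ translates the $e$ periods $\omega(\log\nu_l)$ by arbitrary elements of $\bbC^e$, while fixing the absolute periods.
\end{proof}

Recall that an $\SL_2(\bbR)$-invariant variety has \emph{no REL} if on it the relative periods are locally linear functions of the absolute periods.

\begin{lemma}
\label{lem:reduction}
Let $Y\subset\bbP\Omega\MM_g$ be a closed subvariety defined over $\Qbar$. Suppose that no closed irreducible curve in $Y$ lies in a single stratum. Then all but finitely many Veech surfaces in $Y$ are square-tiled and defined over $\Qbar$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be an invariant variety with no REL. It is algebraic by \cite{F}. If $\bbP\mathcal N\cap Y$ is infinite, it contains a curve, whose closure in $Y$ has a chain of collisions of length one. On that curve $\dim O=\dim O_{\abs}$, which contradicts Lemma~\ref{lem:chain}. Hence $\bbP\mathcal N\cap Y$ is finite.

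By \cite[Theorem 1.5]{EFW}, all but finitely many closed orbits in genus $g$ with trace field other than $\bbQ$ have codimension two in one of finitely many invariant varieties of rank two. Those varieties have dimension four, so they have no REL, and neither does a closed orbit. Thus $Y$ contains only finitely many Veech surfaces that are not square-tiled. Finally, the projectivized orbit of a square-tiled surface is the image of a Hurwitz curve, so it is defined over $\Qbar$. Its finite intersection with $Y$ consists of algebraic points.
\end{proof}

\subsection*{Counting rational planes}
We use the Ax--Schanuel theorem of Bakker--Tsimerman \cite[Theorem 1.1]{BT} in the following form. In the frame bundle of the algebraic flat bundle associated to $\bbH$, the Zariski closure $\calP$ of a horizontal leaf is a principal $G$-bundle over $Y$. If an irreducible analytic germ $U$ in the leaf has Zariski dense image in $Y$, then its Zariski closure $W\subset\calP$ satisfies
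\begin{eqnarray}
\label{eq:AS}
\dim W\geq\dim U+\dim G .
\end{eqnarray}

\begin{lemma}
\label{lem:arc}
Suppose that $Y$ has a chain of collisions of length $e=\dim Y\geq 1$. Let $y(s)$ be a real analytic arc that is Zariski dense in $Y$. Let $\Pi_s\subset V$ be a real analytic and semialgebraic family of two-dimensional subspaces which are defined over $\bbR$, inject into absolute cohomology, and satisfy $\omega_{y(s)}\in\Pi_s$. Then the plane spanned by ${\rm Re}\,\omega$ and ${\rm Im}\,\omega$ in $H^1(X_y,\bbR)$ is locally constant on $Y$.
\end{lemma}

\begin{proof}
Let $U$ be a lift to the leaf of a germ of the complexified arc. The period map is the restriction to the leaf of a dominant $G$-equivariant morphism $\varphi\colon\calP\to O$. The locus where the fibers of $\varphi$ have the generic dimension is open and $G$-invariant. It is therefore the preimage of a dense open subset of $Y$, and $W$ meets it. Let $T$ be the closure of $\varphi(W)$, which is the Zariski closure of the points $[\omega_{y(s)}]$. By \eqref{eq:AS},
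$$1+\dim G\leq\dim W\leq\dim T+(e+\dim G-\dim O).$$
Combining this with Lemma~\ref{lem:chain}, we get $\dim O_{\abs}\leq\dim T-1$.

The lines $\bbP\Pi_s$ sweep out a set whose Zariski closure $R$ is irreducible of dimension at most two, and $T\subset R$. If $\dim T\leq 1$, then $O_{\abs}$ is a point. Otherwise $R=T\subset O$. Then $O_{\abs}$ has dimension at most one and contains the absolute projection of $\bbP\Pi_s$, so it equals this line, which is defined over $\bbR$. In both cases the absolute class of $\omega$ stays in the complexification of a fixed real plane.
\end{proof}

\begin{proposition}
\label{prop:counting}
Let $Y$ be as in Section~\ref{sec:heights}, and suppose that every irreducible closed subvariety $Y'\subset Y_{\bbC}$ has a chain of collisions of length $\dim Y'$. If $h(y)\ll\log c(y)$ on an infinite set of square-tiled points, then $Y_{\bbC}$ contains a closed subvariety of positive dimension consisting of torus covers.
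\end{proposition}

\begin{proof}
By Lemma~\ref{lem:tiling} and Northcott's theorem, $d=d(y)$ is unbounded on the given set. Cover $Y(\bbC)$ by finitely many simply connected sets that are either relatively compact and subanalytic, or sectors around the points of $\overline Y\setminus Y$. On each of them trivialize $\bbH$ and its subsystem $H_1(X_y,\bbZ)$. The Gauss--Manin connection has regular singularities and quasi-unipotent local monodromy. Hence on each set the period map is definable in $\bbR_{\rm an,exp}$. Moreover, the Hodge norms of the basis vectors, viewed in $\Lie J_y$, and of the dual basis of $H^1(X_y,\bbZ)$ are bounded by a power of the inverse distance to $\overline Y\setminus Y$.

Since $h(y)\ll\log(2d)$, at least half of the $d$ conjugates of $y$ over $k$ are at distance $\gg d^{-C}$ from $\overline Y\setminus Y$. One of our sets, say $D$, contains $\gg d$ of these. Apply Lemma~\ref{lem:tiling} to such a conjugate $y'$. Since $u\in I_{y'}$, it defines a homomorphism
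$$M\colon\bbH_{y'}\to H_1(X_{y'},\bbZ),\qquad(a,\gamma)\mapsto u\gamma,$$
whose matrix has integer entries of size $\ll d^C$. The image of $u$ is an elliptic curve and $\omega$ is pulled back by $u$. So $(M,y')$ belongs to the definable set $\Sigma$ of all pairs consisting of a real matrix and a point of $D$ such that
\begin{enumerate}[(a)]
\item the matrix and its restriction to absolute homology both have rank two;
\item the period vector of $\omega$ lies in the complex row space of the matrix.
\end{enumerate}

The counting theorem of Habegger--Pila \cite[Corollary 7.2]{HP} says the following. For $\varepsilon>0$ there is a constant $C_\varepsilon$ with this property: if more than $C_\varepsilon H^\varepsilon$ points of $D$ occur in $\Sigma$ together with a rational matrix of multiplicative height at most $H$, then $\Sigma$ contains a continuous path $(M(s),y(s))$, $s\in[0,1]$, such that $M(s)$ is semialgebraic, $y(s)$ is nonconstant, and $y(0)$ is one of these points. The path is real analytic on $(0,1)$. We can apply this with $H\ll d^C$ and $\varepsilon=1/(2C)$ once $d$ is large.

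Let $Y'$ be the Zariski closure of the arc $y(s)$. Apply Lemma~\ref{lem:arc} to $Y'$, with $\Pi_s$ the row space of $M(s)$. The plane spanned by ${\rm Re}\,\omega$ and ${\rm Im}\,\omega$ is then locally constant on $Y'$. It is rational at $y(0)$, hence everywhere on $Y'$. So at each point of $Y'$ the absolute periods of $\omega$ form a lattice in $\bbC$, which means that the point is a torus cover.
\end{proof}

\subsection*{Proofs of the finiteness theorems}
It remains to verify the height hypothesis of Proposition~\ref{prop:counting}.

\begin{proof}[Proof of Theorem~\ref{thm:collision}]
We may assume that $Z$ is closed and contains infinitely many Veech surfaces. Let $Y$ be a smooth finite cover of $Z$ that carries a family. By Lemma~\ref{lem:reduction}, $Y$ has infinitely many square-tiled points. By hypothesis, two of the sections $z_i$ meet at some point $y_0\in Y$. The divisor $\Delta=y_0$ is ample on $\overline Y$, so Proposition~\ref{prop:integral} gives $h(y)\ll\log c(y)$. Since $Y\supset\{y_0\}$ is a chain of collisions, Proposition~\ref{prop:counting} shows that $Y$ consists of torus covers.
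\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
Assume that (i) fails and that $\bbP\Omega B$ contains infinitely many Veech surfaces. We must prove (ii). By Lemma~\ref{lem:reduction}, infinitely many of these surfaces are square-tiled, algebraic, and contained in one irreducible component of the intersection of $\bbP\Omega B$ with a stratum. Let $Y$ be a finite normal cover of the closure of this component that carries a family. It is projective.

Since (i) fails, on every closed irreducible subvariety of $Y_{\bbC}$ of positive dimension two generically distinct zeros meet. They do so in codimension one, because the $\Delta_{ij}$ are Cartier. By induction, the hypothesis of Proposition~\ref{prop:counting} on chains of collisions holds. We claim that all square-tiled points of $Y$ satisfy
\begin{eqnarray}
\label{eq:goal}
h(y)\ll\log c(y).
\end{eqnarray}
Note that $h_\kappa$ is bounded below on $Y$, since $\kappa$ is ample on $B$. Note also that
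$$2g-\tfrac32\leq\kappa_\mu\leq 3g-3 .$$

Suppose first that $4\lambda_1-(g-1)\eta$ is ample on $Y$. Three times this class is $\kappa-(3g-3)\eta$. By Theorem~\ref{thm:height}, its height at $y$ equals
$$\Big(1-\frac{3g-3}{\kappa_\mu}\Big)h_\kappa(y)+O(\log c(y)).$$
The coefficient is nonpositive, which proves \eqref{eq:goal}. This case includes every $Y$ that maps to a point of $\MM_g$.

Now suppose that $B$ is a curve dominated by $Y$. We may assume that $\calX$ is pulled back from a smooth family $f\colon\calC\to B'$, where $B'$ is a smooth finite cover of $B$. The classes $\kappa$ on $B'$ and $K_f$ on the surface $\calC$ are ample, and $K_f^2=\deg\kappa$. We show that the zeros of a square-tiled point of large height are confined to a fixed curve in $\calC$. This is a geometric version of the bound for the essential minimum in \cite{Z}. Set $a=2/(8g-7)$. Then
$$(K_f-af^*\kappa)^2=\big(1-(4g-4)a\big)\deg\kappa>0 .$$
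This class also has positive degree on the fibers, so it is big. Hence there are $\varepsilon>0$ and a curve $\Gamma\subset\calC$, possibly reducible, such that
\begin{eqnarray}
\label{eq:big}
h_{K_f}(z)-a\,h_\kappa(f(z))\geq\varepsilon\,h_{K_f}(z)-O(1)\quad\text{for all } z\in\calC(\Qbar)\setminus\Gamma .
\end{eqnarray}
On the other hand, Theorem~\ref{thm:height} gives
\begin{eqnarray}
\label{eq:psi}
h_{K_f}(z_i(y))=\frac{h_\kappa(y)}{(m_i+1)\kappa_\mu}+O(\log c(y)),
\end{eqnarray}
and here $(m_i+1)\kappa_\mu\geq 4g-3>1/a$.

If $z_i(y)\notin\Gamma$ for some $i$, then \eqref{eq:big} and \eqref{eq:psi} imply $h_\kappa(y)\ll\log c(y)$. By \eqref{eq:psi} the same bound holds for every $h_{\psi_j}(y)$. The class $\sum\psi_j$ is ample, because $(z_1,\ldots,z_n)\colon Y\to\calC^n$ is finite. So \eqref{eq:goal} holds for these points.

The remaining points lie in the closed subset of $Y$ where all $z_i$ belong to $\Gamma$. Each of its components either maps to a point of $B$ or is a curve. A component of the first kind is covered by the ample case. A component of the second kind has a collision, so \eqref{eq:goal} holds on it as in the proof of Theorem~\ref{thm:collision}. This proves the claim.

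By Proposition~\ref{prop:counting}, $Y_{\bbC}$ contains a complete curve of torus covers, along which the rational plane spanned by ${\rm Re}\,\omega$ and ${\rm Im}\,\omega$ is locally constant. The $j$-invariant of the period lattice is holomorphic on this curve, hence constant. The curve is not contracted in $\MM_g$, because a fixed Riemann surface carries only countably many torus covers $[\omega]$. Its image in $B$ satisfies (ii).
\end{proof}

\section{A pencil in the gothic locus}
\label{sec:gothic}

Let $E$ be the plane cubic $y^3=x^3-1$, and let $p_1,p_2,p_3$ be its three flexes on the line $y=0$. They are cocritical points of the projection $x$, so $(E,p_1,p_2,p_3)$ is a point of the flex locus in $\MM_{1,3}$. Over it lies the pencil of quadratic differentials
$$q_s=\frac{(x-s)\,dx^2}{y^5},\qquad s^3\neq 1,$$
with simple zeros on the fiber $x=s$ and simple poles at the $p_i$. The canonical double covers carry the differentials
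$$\omega_s=(x-s)^{1/2}(x^3-1)^{-5/6}\,dx .$$
They form a curve in the gothic locus, namely the one containing the unfoldings of the quadrilaterals of type $(1,1,1,9)$ in \cite{MMW, EMMW}. We recall why it contains infinitely many Veech surfaces.

The form $\omega_s$ lives on a cyclic cover of $\bbP^1$ of degree six with four branch points. The eigenspace of the deck group that contains it has dimension two and is defined over $\bbQ(\sqrt{-3})$. It is spanned by the holomorphic forms $\omega_s$ and $\partial_s\omega_s$. Hence $s\mapsto[\omega_s]$ is locally a nonconstant map to the projectivized eigenspace. For infinitely many $s$ the line $[\omega_s]$ is defined over $\bbQ(\sqrt{-3})$, and then the periods of $\omega_s$ form a lattice. The zeros of $\omega_s$ are fixed by an involution that negates $\omega_s$, so their images in the quotient torus differ by $2$-torsion. Thus these members are square-tiled, while the general member is not a torus cover.

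This curve lies in the stratum $\bbP\Omega\MM_4(2,2,2)$, so the hypothesis of Theorem~\ref{thm:collision} cannot be dropped. Moreover, a single closed orbit contains only finitely many $[q_s]$. Therefore $(E,p_1,p_2,p_3)$ lies on infinitely many Teichm\"uller curves generated by quadratic differentials. Pulling the pencil back to a fixed cover of $E$ that is ramified at every preimage of the $p_i$ gives a point of some $\MM_g$ with the same property. Hence Theorem~\ref{thm:complete} fails for quadratic differentials, even when $B$ is a point.

\begin{thebibliography}{EMMW}

\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BHM]{BHM} M. Bainbridge, P. Habegger, and M. M\"oller, \emph{Teichm\"uller curves in genus three and just likely intersections in $\mathbf G_m^n\times\mathbf G_a^n$}, Publ. Math. IH\'ES 124 (2016).

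\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, Forum Math. Sigma 13 (2025).

\bibitem[BU]{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

\bibitem[BG]{BG} V. Bosser and \'E. Gaudron, \emph{Logarithmes des points rationnels des vari\'et\'es ab\'eliennes}, Canad. J. Math. 71 (2019).

\bibitem[C]{C} D. Chen, \emph{Dynamical invariants and intersection theory on the flex and gothic loci}, arXiv preprint (2021).

\bibitem[CM]{CM} D. Chen and M. M\"oller, \emph{Nonvarying sums of Lyapunov exponents of Abelian differentials in low genus}, Geom. Topol. 16 (2012).

\bibitem[CY]{CY} D. Chen and F. Yu, \emph{An algebro-geometric perspective on the topology of moduli spaces of differentials}, arXiv:2601.13127.

\bibitem[Co]{Co} R. Coleman, \emph{Ramified torsion points on curves}, Duke Math. J. 54 (1987).

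\bibitem[DO]{DO} C. Daw and M. Orr, \emph{The large Galois orbits conjecture under multiplicative degeneration}, arXiv:2306.13463.

\bibitem[EFW]{EFW} A. Eskin, S. Filip, and A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).

\bibitem[EMMW]{EMMW} A. Eskin, C. McMullen, R. Mukamel, and A. Wright, \emph{Billiards, quadrilaterals and moduli spaces}, J. Amer. Math. Soc. 33 (2020).

\bibitem[F]{F} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).

\bibitem[GR1]{GR1} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).

\bibitem[GR2]{GR2} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu 24 (2025).

\bibitem[GJ]{GJ} E. Gutkin and C. Judge, \emph{Affine mappings of translation surfaces: geometry and arithmetic}, Duke Math. J. 103 (2000).

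\bibitem[HP]{HP} P. Habegger and J. Pila, \emph{O-minimality and certain atypical intersections}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[KL]{KL} B. Klingler and L. Lerer, \emph{Abelian differentials and their periods: the bi-algebraic point of view}, arXiv:2202.06031.

\bibitem[Ma]{Ma} D. Masser, \emph{Linear relations on algebraic groups}, in New Advances in Transcendence Theory, Cambridge Univ. Press, 1988.

\bibitem[MW]{MW} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994).

\bibitem[MZ]{MZ} D. Masser and U. Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. 132 (2010).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel, and A. Wright, \emph{Cubic curves and totally geodesic subvarieties of moduli space}, Ann. of Math. 185 (2017).

\bibitem[M\"o]{Mo} M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).

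\bibitem[Mu]{Mu} S. Mullane, \emph{Semipositivity and complete subvarieties of projectivised strata of holomorphic differentials}, arXiv:2610.41287.

\bibitem[PZ]{PZ} J. Pila and U. Zannier, \emph{Rational points in periodic analytic sets and the Manin--Mumford conjecture}, Rend. Lincei Mat. Appl. 19 (2008).

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).

\bibitem[Z]{Z} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. 112 (1993).

\end{thebibliography}

\end{document}
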